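\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Random walks, contracted hypersurfaces, and the Cremona groups}
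\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the Poisson boundary of random walks on Cremona groups of every dimension. Along a sample path, some hypersurfaces of projective space get contracted and stay so forever. We show that this random set of hypersurfaces accounts for all bounded harmonic functions.

The result holds for strongly primitive groups of birational transformations of any complex projective variety, provided they are not pseudo-regularizable and have no invariant mean on their exceptional divisors. No hyperbolic space is used. Its place is taken by a counting theorem for birational maps, which comes from the positivity of adjoint divisors.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Cremona group} in dimension $d$ is the group $\Bir(\PP^d)$ of birational self-maps of complex projective $d$-space. For $d=2$ it acts on an infinite dimensional hyperbolic space. This action is behind the theorem of Cantat and Lamy \cite{CL} that the group is not simple, and Maher and Tiozzo \cite{MT} used it to describe random walks on the group, and in particular their Poisson boundary. As they point out, their methods stop at dimension two, because for $d\ge3$ there is no invariant quadratic form from which to build a hyperboloid.

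In this paper we describe the Poisson boundary in all dimensions, by following a different feature of a birational map: the hypersurfaces it contracts.

Let $G$ be a countable group of Cremona transformations, and let $\mu$ be a probability measure on $G$. We always assume that $\mu$ is \emph{generating}, i.e.\ that its support generates $G$ as a semigroup. Choose independent elements $g_1,g_2,\dots$ with law $\mu$, and set
$$w_n:=g_1g_2\cdots g_n .$$
Thus $w_n^{-1}$ is the map which applies first $g_1^{-1}$, then $g_2^{-1}$, and so on. Our main result for the Cremona group is the following. Throughout, hypersurfaces are irreducible.

\begin{theorem}\label{T:cremona}
Let $d\ge2$, and let $G<\Bir(\PP^d)$ be a countable group which contains a Zariski dense subgroup of $\PGL_{d+1}(\C)$ and at least one non-linear map. Let $\mu$ be a generating measure on $G$ with finite entropy and finite first moment. Then:
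\begin{enumerate}
\item for almost every sample path $\omega=(w_n)$, each hypersurface of $\PP^d$ is contracted by $w_n^{-1}$ either for all large $n$ or for only finitely many $n$;
\item the set
$$\xi(\omega):=\{\text{hypersurfaces contracted by }w_n^{-1}\text{ for all large }n\}$$
is almost surely infinite;
\item the space of such sets, with the law of $\xi$, is a model for the Poisson boundary of $(G,\mu)$.
\end{enumerate}
\end{theorem}

Here \emph{finite entropy} means $H(\mu):=-\sum\mu(g)\log\mu(g)<\infty$, and \emph{finite first moment} means $\sum\mu(g)\log\deg g<\infty$. Statement (3) says that every measurable function of the sample path which is invariant under $(w_n)\mapsto(w_{n+1})$ is almost surely a function of $\xi$. Note that $\xi$ is a bare set: it does not record when, in which order, or onto what its elements were contracted.

The theorem applies, for instance, to the group of all Cremona transformations defined over $\mathbb Q$, and to every finitely supported generating measure on the group generated by $\PGL_{d+1}(\Z)$ and the involution $[x_0:\dots:x_d]\mapsto[x_0^{-1}:\dots:x_d^{-1}]$. Even for $d=2$, it gives a model for the boundary quite different from the one in \cite{MT}.

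\subsection{General setup. Admissible groups}

Theorem \ref{T:cremona} is a special case of a result which needs neither linear maps nor rationality. Let $X$ be a smooth complex projective variety of dimension $d\ge2$. Let $\cH$ be the set of its hypersurfaces, and let $\cD\supset\cH$ be the set of \emph{divisors over $X$}, i.e.\ of hypersurfaces in all birational models of $X$ (see Section \ref{S:bir}). The group $\Bir(X)$ acts on $\cD$, and $\cH\setminus g\cH$ is the set of hypersurfaces contracted by $g^{-1}$. The number
$$e(g):=\#(\cH\sd g\cH)$$
is finite. Given a countable group $G<\Bir(X)$, its \emph{walls} are the elements of the countable $G$-invariant set
$$\cW:=\bigcup_{g\in G}(\cH\sd g\cH).$$

\begin{definition}\label{D:adm}
A countable group $G<\Bir(X)$ is \emph{admissible} if:
\begin{enumerate}
\item it is \emph{strongly primitive}: no finite index subgroup preserves a subfield $\C\subset F\subset\C(X)$ with $0<\operatorname{trdeg}_\C F<d$;
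\item it is \emph{not pseudo-regularizable}: no $G$-invariant subset of $\cD$ differs from $\cH$ by a finite set;
\item there is no $G$-invariant mean on $\cW$.
\end{enumerate}
\end{definition}

The first condition says that no finite index subgroup preserves a rational fibration. By Cantat and Cornulier \cite{CC}, the second says that $G$ is not conjugate to a group of pseudo-automorphisms of a quasi-projective variety; we only use it in the form given above. The third plays the role of non-elementarity. It holds, for example, if $G$ is non-amenable and walls have amenable stabilizers.

\begin{theorem}[Poisson boundary for admissible groups]\label{T:main}
Let $G<\Bir(X)$ be admissible, and let $\mu$ be a generating measure on $G$ with finite entropy and with $\sum\mu(g)\log(1+e(g))<\infty$. Then:
\begin{enumerate}
\item almost surely, the sets $w_n\cH$ converge pointwise to a set $\cH_+\subset\cD$;
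\item the set $\xi:=\cH\setminus\cH_+$ is almost surely infinite, and $\cH_+$ is almost surely a measurable function of $\xi$;
\item the space of sets $\xi$, with its hitting measure, is a model for the Poisson boundary of $(G,\mu)$.
\end{enumerate}
\end{theorem}

It is not clear a priori that $G$ acts on the space of sets $\xi$. This is a consequence of (2), and the action is $g\cdot\xi=\cH\setminus g\cH_+$.

\subsection{Volume preserving maps}

A second class of admissible groups comes from maps which multiply the form
$$\lambda:=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}$$
by a constant. We call such maps \emph{volume preserving}. Examples are the monomial maps, given by $\mathrm{GL}_d(\Z)$, and the mutation $x_2\mapsto(1+x_1)x_2$.

\begin{theorem}\label{T:volume}
Let $d\ge3$, and let $G<\Bir(\PP^d)$ be a countable group of volume preserving maps. Suppose that $G$ contains a finite index subgroup of $\SL_d(\Z)$, and at least one map which is not an automorphism of $(\C^*)^d$. Then the conclusions of Theorem \ref{T:cremona} hold for every generating measure on $G$ with finite entropy and finite first moment.
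\end{theorem}

\subsection{Sets of general type}

In \cite{MT}, the WPD property is what bounds the number of group elements near a geodesic. We replace it by the following notion. For a finite set $\Sigma\subset\cD$ and a smooth projective model $W$ of $X$, let $\Sigma_W$ be the sum of those elements of $\Sigma$ which are hypersurfaces of $W$.

\begin{definition}
A finite set $\Sigma\subset\cD$ is \emph{of general type} if the divisor $K_W+\Sigma_W$ is big for every smooth projective model $W$.
\end{definition}

Such a set has finite stabilizer in $\Bir(X)$. Our main geometric result says more: to determine a birational map up to polynomially many choices, it is enough to know those elements of a set of general type which it sends to hypersurfaces of $X$.

\begin{theorem}[Counting birational maps]\label{T:count}
Let $P\subset\cD$ be a set of general type with $s$ elements. Then there is a constant $C_P$ such that for every $R\ge1$ and every finite set $S\subset\cH$,
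$$\#\{g\in\Bir(X)\ :\ e(g)\le R,\ \ gP\cap\cH\subseteq S\}\le C_P\,(R+\#S)^s .$$
\end{theorem}

No bound on the degree of $g$ is assumed, and nothing is assumed about the elements of $gP$ which are exceptional over $X$. To use this theorem, we need the walk to produce sets of general type. Let $\cH_-$ be the limit of $w_n\cH$ as $n\to-\infty$ along a bi-infinite sample path.

\begin{theorem}[Existence of sets of general type]\label{T:exist}
Under the hypotheses of Theorem \ref{T:main}, there is a set $P\subset\cD$ of general type such that
$$\PP(P\cap\cH_-\cap\cH_+=\varnothing)>0 .$$
\end{theorem}

These two results fit together as follows. By Theorem \ref{T:exist}, at a positive proportion of times $n$, all hypersurfaces of $X$ which lie in $w_nP$ belong to $\xi$. Since there is no invariant mean on the walls, only subexponentially many elements of $\xi$ are plausible candidates for them. By Theorem \ref{T:count}, the set $\xi$ then determines $w_n$ up to subexponentially many choices.

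\subsection{Earlier work}

The identification of the Poisson boundary for the plane Cremona group in \cite{MT} holds for all actions with a WPD element on a hyperbolic space, and the moment condition for such actions was later removed by Chawla, Forghani, Frisch and Tiozzo \cite{CFFT}. In dimension three, these results cover the tame automorphism group, by work of Lamy and Przytycki \cite{LP}. Nerri\`ere \cite{Ner} recently constructed limit currents for generic random walks in the plane. In higher dimension, much has been learned about normal subgroups \cite{BLZ} and dynamical degrees \cite{DF}, but we know of no published description of the Poisson boundary for the groups in Theorems \ref{T:cremona} and \ref{T:volume} when $d\ge3$.

The action on $\cD$, with its commensurated subset $\cH$, was introduced in this context by Cantat and Cornulier \cite{CC}, and Lonjou and Urech \cite{LU} built from it an action on a CAT(0) cube complex. For proper actions on finite dimensional cube complexes, Poisson boundaries were described by Nevo and Sageev \cite{NS} and by Fern\'os \cite{Fer}. Here the complex is infinite dimensional, and the action need not be proper. The convergence of $w_n\cH$ is an instance of the stabilization of lamp configurations, which goes back to Kaimanovich and Vershik \cite{KV}; see also \cite{KaiF}. For wreath products, limit configurations were shown to give the whole boundary by Lyons and Peres \cite{LyP} and by Frisch and Silva \cite{FS}. Like these authors, we rely on Kaimanovich's conditional entropy criterion \cite{Kai}.

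On the geometric side, the use of logarithmic forms in Section \ref{S:exist} follows Jouanolou \cite{Jou} and Cantat \cite{Can}, and the finiteness of stabilizers in Lemma \ref{L:gt} is a variant of a theorem of Iitaka \cite[Chapter 11]{Iit}. The combinatorial step in the proof of Theorem \ref{T:count} is a sunflower argument, as in \cite{ER}, \cite{ALWZ}.

\subsection{Further questions}

Our results leave the following points open.
\begin{enumerate}
\item How far can condition (3) of Definition \ref{D:adm} be weakened? Some such condition is needed, since for a recurrent walk on a cyclic group the sets $w_n\cH$ need not converge.
\item What is the Poisson boundary of a pseudo-regularizable group, such as a group of polynomial automorphisms of $\C^d$? Our method gives nothing in this case.
\item Is every admissible group acylindrically hyperbolic? We do not obtain any analog of the results of \cite{MT} on normal closures.
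\end{enumerate}

\section{Background material}\label{S:back}

Let $G$ be a countable group and $\mu$ a generating measure. We work with bi-infinite sequences $\omega=(g_t)_{t\in\Z}$ of independent increments of law $\mu$, and define $w_t$ for all $t\in\Z$ by $w_0=1$ and $w_t=w_{t-1}g_t$. The shift $\theta$ on the space of increments is ergodic, and $w_t(\theta^n\omega)=w_n^{-1}w_{n+t}$.

\subsection{Random walks on countable $G$-sets}

We will use two standard facts.

\begin{lemma}\label{L:gap}
Let $\cW$ be a countable $G$-set with no invariant mean. Then there are constants $C$ and $c<1$ such that for all finite sets $Y,Y'\subset\cW$ and all $n\ge0$,
$$\PP(w_nY\cap Y'\neq\varnothing)\le Cc^n(\#Y\cdot\#Y')^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be the representation of $G$ on $\ell^2(\cW)$. The probability in question is at most $\langle\pi(\mu)^n1_Y,1_{Y'}\rangle$, so it suffices to show that $\pi(\mu)$ has spectral radius less than $1$. If not, there are unit vectors $f_j$ and a complex number $z$ with $|z|=1$ and $\|\pi(\mu)f_j-zf_j\|\to0$. Taking the scalar product with $zf_j$ shows that $\|\pi(g)f_j-zf_j\|\to0$ for each $g$ in the support of $\mu$. Hence the vectors $|f_j|$ are almost invariant under $G$, and any limit point of $|f_j|^2$ is an invariant mean.
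\end{proof}

\begin{lemma}\label{L:equiv}
Let $\Phi$ be a measurable map from the space of increments to a countable $G$-set, with $\Phi(\theta\omega)=g_1^{-1}\Phi(\omega)$ almost surely. Then $\Phi(\omega)$ almost surely has a finite $G$-orbit.
\end{lemma}

\begin{proof}
Suppose that $\PP(\Phi=x)>0$. By the ergodic theorem, for almost every $\omega$ with $\Phi(\omega)=x$, the sequence $w_n^{-1}x=\Phi(\theta^n\omega)$ returns to $x$ with positive frequency. Thus the irreducible Markov chain $(w_n^{-1}x)$ on the orbit $Gx$ is positive recurrent. Since the counting measure is stationary for this chain, the orbit is finite.
\end{proof}

\subsection{The entropy criterion}

Let $b$ be a measurable function of $(g_t)_{t\ge1}$, with values in a standard Borel $G$-space, such that $b(\omega)=g_1b(\theta\omega)$. The target, with the law of $b$, is then a \emph{$\mu$-boundary}, i.e.\ an equivariant quotient of the Poisson boundary. Let $p_n^b(g):=\PP(w_n=g\mid b)$.

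\begin{theorem}[{\cite[Theorems 4.5 and 4.6]{Kai}}]\label{T:kai}
If $\mu$ has finite entropy, then $-\frac1n\log p_n^b(w_n)$ converges almost surely to a constant $h_b\ge0$. The $\mu$-boundary given by $b$ is the Poisson boundary if and only if $h_b=0$.
\end{theorem}

\begin{corollary}\label{C:crit}
Let $\mu$ have finite entropy, and let $Q_n\subset G$ be finite sets depending measurably on $b$. Suppose that almost surely $\#Q_n\le\exp(o(n))$ and $w_n\in Q_n$ for infinitely many $n$. Then $b$ gives the Poisson boundary.
\end{corollary}

\begin{proof}
Suppose $h_b>0$. Given $b$, the probability that $w_n\in Q_n$ and $p_n^b(w_n)\le\exp(-nh_b/2)$ is at most $\#Q_n\exp(-nh_b/2)$, which is summable. By Borel--Cantelli and Theorem \ref{T:kai}, almost surely $w_n\in Q_n$ for only finitely many $n$, a contradiction.
\end{proof}

\section{Background on birational transformations}\label{S:bir}

\subsection{Models and divisors}

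A \emph{model} is a smooth projective variety $W$ together with a birational map $W\dashrightarrow X$. It \emph{dominates} another model $W'$ if the induced map $W\dashrightarrow W'$ is a morphism. Any finite collection of models is dominated by a common one. A hypersurface of $W$ defines a valuation of $\C(X)$, and we identify it with this valuation. We write $\Div(W)$ for the set of hypersurfaces of $W$, so that $\cH=\Div(X)$ and $\cD=\bigcup_W\Div(W)$.

The group $\Bir(X)$ acts on $\cD$ by $(gv)(\varphi):=v(\varphi\circ g)$. It also acts on models, by composition with the map to $X$, and $\Div(gW)=g\Div(W)$. In particular, it preserves the class of sets of general type.

If $W$ dominates both $X$ and $gX$, then each of the two morphisms has exactly $\rho(W)-\rho(X)$ exceptional divisors, where $\rho$ is the Picard number. Hence
\begin{equation}\label{E:balance}
\#(\cH\setminus g\cH)=\#(g\cH\setminus\cH)=\tfrac12e(g).
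\end{equation}
Moreover, $e(g^{-1})=e(g)$ and $e(gh)\le e(g)+e(h)$. On $\PP^d$, the hypersurfaces contracted by $g$ are the components of its Jacobian, so
\begin{equation}\label{E:jac}
e(g)\le2(d+1)(\deg g-1),
\end{equation}
and $e(g)=0$ only if $g$ is linear.

\subsection{Positivity and discrepancies}

We write $D\succeq D'$ if $D-D'$ is pseudo-effective. If $D\succeq D'$ and $D'$ is big, then $D$ is big. Bigness and pseudo-effectivity are preserved by pullback and pushforward under birational morphisms. In particular, to show that $\Sigma$ is of general type it suffices to consider models which dominate a given one.

Let $B$ be a $\mathbb Q$-divisor on a model $W_0$. The \emph{discrepancy} $a(v)$ of $(W_0,B)$ along $v\in\cD$ is defined by the formulas
$$K_W=p^*(K_{W_0}+B)+\sum_{v\in\Div(W)}a(v)\,v$$
for birational morphisms $p\colon W\to W_0$. For $v\in\Div(W_0)$, it is minus the coefficient of $v$ in $B$. We need the following facts (see \cite[Corollary 2.31 and Proposition 2.36]{KM}).
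\begin{itemize}
\item[(D1)] If $B=0$, then $a(v)\ge1$ for all $v\notin\Div(W_0)$.
\item[(D2)] If $B$ is a sum of disjoint smooth hypersurfaces, then $a(v)\ge0$ for all $v\notin\Div(W_0)$.
\item[(D3)] If $B$ has simple normal crossings and coefficients in $[0,1)$, then $a(v)>-1$ for all $v$, and $a(v)<0$ for only finitely many $v$.
\end{itemize}

\subsection{Logarithmic forms}

A rational $1$-form on $X$ is \emph{logarithmic} if it is a section of $\Omega^1_W(\log B)$ for some model $W$ and some reduced simple normal crossing divisor $B$. The same is then true on any log resolution of $(W,B)$, so logarithmic forms make up a $\Bir(X)$-invariant complex vector space. They are closed \cite[3.2.14]{Del}. Along each $v\in\cD$, such a form has a constant residue, which vanishes if and only if the form is regular along $v$.

If $B$ has $k$ components, the residue sequence gives
\begin{equation}\label{E:res}
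\dim H^0(W,\Omega^1_W(\log B))\ge k-\rho(W),
\end{equation}
because its connecting map $\C^k\to H^1(W,\Omega^1_W)$ takes values in the span of the divisor classes.

\section{Counting birational maps}\label{S:count}

In this section we prove Theorem \ref{T:count}. Fix an ample divisor $A$ on $X$.

\subsection{Basic properties of sets of general type}

\begin{lemma}\label{L:gt}
Let $\Sigma\subset\cD$ be of general type.
\begin{enumerate}
\item There is $a>0$ such that $K_W+\Sigma_W\succeq a\,\pi^*A$ for every model $\pi\colon W\to X$ which dominates $X$.
\item The group $\Gamma$ of elements of $\Bir(X)$ which fix every element of $\Sigma$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a model $W_1$, dominating $X$, on which all elements of $\Sigma$ are disjoint smooth hypersurfaces. By (D2), for every birational morphism $p\colon W\to W_1$ the divisor
\begin{equation}\label{E:can}
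K_W+\Sigma_W-p^*(K_{W_1}+\Sigma_{W_1})
\end{equation}
is effective. Since $K_{W_1}+\Sigma_{W_1}$ is big, we can choose $a$ so that (1) holds on $W_1$. It then holds on all models which dominate $W_1$, and hence in general by pushforward.

To prove (2), choose $m$ such that $V:=H^0(W_1,m(K_{W_1}+\Sigma_{W_1}))$ defines a birational map onto a projective variety $Y$. As \eqref{E:can} is effective, $V$ is the space of rational $m$-canonical forms which have order at least $-m$ along the elements of $\Sigma$, and are regular along all other elements of $\cD$. Thus $\Gamma$ acts on $V$, and $\Gamma$ is the group of projective automorphisms of $Y$ which fix every element of $\Sigma$.

A valuation $v$ determines a flag in each graded piece of the homogeneous coordinate ring of $Y$, given by the order of vanishing along $v$. A projective automorphism fixes $v$ if and only if it preserves all these flags. This is a closed condition, so $\Gamma$ is a linear algebraic group.

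If $\Gamma$ is infinite, it contains a copy $L$ of $\mathbb G_a$ or $\mathbb G_m$. By Rosenlicht's theorem \cite{Ros}, there is then a model $W=Z\times\PP^1$ on which $L$ acts trivially on $Z$ and in the standard way on $\PP^1$. Let $\ell$ be a general fiber of $W\to Z$. The only $L$-invariant hypersurfaces which can meet $\ell$ are $Z\times\{0\}$ and $Z\times\{\infty\}$, so $(K_W+\Sigma_W)\cdot\ell\le-2+2=0$. This is impossible, as a big divisor has positive degree on a covering family of curves.
\end{proof}

The next lemma is our source of sets of general type.

\begin{lemma}\label{L:source}
Let $B$ be a reduced simple normal crossing divisor on a model $W_0$, with $K_{W_0}+B$ big. Then there is a set $P$ of general type such that $P\cap\Div(W_0)$ consists of the components of $B$.
\end{lemma}

\begin{proof}
For small rational $\epsilon>0$, the divisor $K_{W_0}+(1-\epsilon)B$ is still big. Let $P$ be the set of $v\in\cD$ along which $(W_0,(1-\epsilon)B)$ has negative discrepancy. By (D3), the set $P$ is finite, and for every birational morphism $p\colon W\to W_0$ the divisor $K_W+P_W-p^*(K_{W_0}+(1-\epsilon)B)$ is effective.
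\end{proof}

\subsection{An averaging argument}

Suppose that we are given many translates of a set of general type. We now show that divisors which belong to only one translate, and which are exceptional over the models attached to the others, can be discarded. The reason is that a single copy of $K_W$ contains all of them at once.

\begin{proposition}\label{P:average}
For every set $P$ of general type there is an integer $M$ with the following property. Let $h_1,\dots,h_M\in\Bir(X)$, and let $\Sigma,Y_1,\dots,Y_M$ be finite subsets of $\cD$ such that:
\begin{enumerate}
\item $h_iP\subseteq\Sigma\cup Y_i$ for all $i$;
\item the sets $Y_i$ are pairwise disjoint;
\item $Y_i\cap h_j\cH=\varnothing$ whenever $i\neq j$.
\end{enumerate}
Then $\Sigma$ is of general type.
\end{proposition}

\begin{proof}
Let $a$ be given by Lemma \ref{L:gt} for $P$, choose $b>0$ with $K_X+bA\succeq0$, and let $M>1+b/a$. Let $W$ be any model which dominates all the $h_iX$. Denote by $\pi_i\colon W\to X$ the morphism to $h_iX$, and set $A_i:=\pi_i^*A$ and $Y:=\sum_i(Y_i)_W$.

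By (1) and Lemma \ref{L:gt}, transported by $h_i$, we have $K_W+\Sigma_W+(Y_i)_W\succeq aA_i$. Summing over $i$ gives
\begin{equation}\label{E:av1}
MK_W+M\Sigma_W+Y\succeq a\sum_iA_i .
\end{equation}
On the other hand, by (2) and (3), the divisor $\sum_{i\neq j}(Y_i)_W$ is reduced and $\pi_j$-exceptional. Hence, by (D1),
$$\sum_{i\neq j}(Y_i)_W\preceq K_W-\pi_j^*K_X\preceq K_W+bA_j .$$
Summing over $j$ gives
\begin{equation}\label{E:av2}
(M-1)\,Y\preceq MK_W+b\sum_jA_j .
\end{equation}
Combining \eqref{E:av1} and \eqref{E:av2}, we obtain
$$\frac{M^2}{M-1}\,K_W+M\Sigma_W\succeq\Big(a-\frac{b}{M-1}\Big)\sum_iA_i .$$
The right-hand side is big. Thus $K_W+\frac{M-1}{M}\Sigma_W$ is big, and so is $K_W+\Sigma_W$.
\end{proof}

\subsection{Proof of the counting theorem}

\begin{proof}[Proof of Theorem \ref{T:count}]
Let $M$ be given by Proposition \ref{P:average}. By Lemma \ref{L:gt}, there is a common bound $N$ for the orders of the pointwise stabilizers of those subsets of $P$ which are of general type. Set
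$$\Lambda:=M^2s\,(\#S+s+R)+1 .$$
Let $\cG$ be a non-empty finite set of maps $g$ with $e(g)\le R$ and $gP\cap\cH\subseteq S$. It suffices to show that $\#\cG\le N\Lambda^s$.

Start with $P'=\varnothing$ and $\cG'=\cG$. As long as there are $v\in P\setminus P'$ and $u\in\cD$ such that $gv=u$ for a proportion at least $1/\Lambda$ of the maps $g\in\cG'$, add $v$ to $P'$ and keep only those maps in $\cG'$. This stops after at most $s$ steps. At the end, $\#\cG'\ge\#\cG/\Lambda^s$, all maps in $\cG'$ agree on $P'$, and a uniformly chosen $g\in\cG'$ satisfies
\begin{equation}\label{E:spread}
\PP(gv=u)<1/\Lambda\qquad\text{for all }v\in P\setminus P',\ u\in\cD .
\end{equation}

Now choose $h_1,\dots,h_M\in\cG'$ independently and uniformly, and set $\Sigma:=h_1P'$ and $Y_i:=h_i(P\setminus P')$. By \eqref{E:spread}, the probability that some $Y_i$ meets $S$ is at most $Ms\#S/\Lambda$. The set $Y_j\cup(h_j\cH\setminus\cH)$ has at most $s+R$ elements and depends only on $h_j$. So the probability that it meets $Y_i$ for some pair $i\neq j$ is at most $M^2s(s+R)/\Lambda$. These two bounds add up to less than $1$, so we may fix a choice for which neither event occurs.

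For this choice the sets $Y_i$ are pairwise disjoint. Since $h_iP\cap\cH\subseteq S$ and $Y_i\cap S=\varnothing$, the set $Y_i$ is disjoint from $\cH$, and hence from $h_j\cH$ for all $j\neq i$. By Proposition \ref{P:average}, the set $\Sigma$ is of general type, and so is $P'$. As $\cG'$ lies in one coset of the pointwise stabilizer of $P'$, we conclude that $\#\cG'\le N$.
\end{proof}

\section{Convergence of the contracted hypersurfaces}\label{S:conv}

In Sections \ref{S:conv}--\ref{S:poisson}, the group $G$ and the measure $\mu$ are as in Theorem \ref{T:main}, and $C,c$ are the constants given by Lemma \ref{L:gap} for the set of walls. For $t\in\Z$, we write
$$\cH_t:=w_t\cH,\qquad E_t:=\cH_{t-1}\sd\cH_t=w_{t-1}(\cH\sd g_t\cH)=w_t(g_t^{-1}\cH\sd\cH).$$
Thus $E_t\subset\cW$ has $e(g_t)$ elements, and we say that these are \emph{crossed} at time $t$. Let $J=J(\omega)$ be the set of walls which are crossed both at some time $\le0$ and at some time $>0$.

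By the moment condition, $\sum_{t\ge1}\PP(\log(1+e(g_t))>\epsilon t)$ is finite for every $\epsilon>0$. By a diagonal argument and Borel--Cantelli, there is a non-decreasing sequence $r_t\ge1$, with $\log r_t=o(t)$, such that almost surely
$$e(g_t)\le r_{|t|}$$
for all but finitely many $t\in\Z$. We call a time $t$ \emph{ordinary} if this inequality holds.

\begin{proposition}\label{P:conv}
\begin{enumerate}
\item There are constants $C_1$ and $c_1<1$ such that for every finite set $Y\subset\cW$ and every $k\ge0$, the probability that an element of $Y$ is crossed at an ordinary time $t$ with $|t|>k$ is at most $C_1c_1^k(\#Y)^{1/2}$.
\item Almost surely, every wall is crossed only finitely many times. Hence $\cH_t$ converges pointwise to sets $\cH_\pm$ as $t\to\pm\infty$, and $\cH_\pm(\theta\omega)=g_1^{-1}\cH_\pm(\omega)$.
\item Almost surely, $J$ is finite.
\end{enumerate}
\end{proposition}

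\begin{proof}
For $t\ge1$, the element $w_{t-1}$ is independent of $g_t$. Conditioning on $g_t$ and applying Lemma \ref{L:gap}, the probability that $t$ is ordinary and $E_t$ meets $Y$ is at most $Cc^{t-1}(r_t\#Y)^{1/2}$. For $t\le0$, the same argument applies to $w_t^{-1}=g_{t+1}\cdots g_0$. Summing over $t$ gives (1). Statement (2) follows, since $\cW$ is countable and almost all times are ordinary.

Now let $t'\le0<t$. The sets $E_{t'}$ and $E_t$ meet if and only if $g_{t'}^{-1}\cH\sd\cH$ meets $g_{t'+1}\cdots g_{t-1}(\cH\sd g_t\cH)$. So the probability that both times are ordinary and $E_{t'}\cap E_t\neq\varnothing$ is at most $Cc^{t-t'-1}(r_{|t'|}r_t)^{1/2}$. This is summable over all such pairs, so almost surely only finitely many pairs of ordinary times contribute to $J$. Only finitely many walls are crossed at the remaining times, which proves (3).
\end{proof}

Let $\cS$ be the collection of subsets of $\cD$ which differ from $\cH$ by a finite set of walls. It is a countable $G$-set.

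\begin{proposition}\label{P:infinite}
The set $\xi=\cH\setminus\cH_+$ is almost surely infinite.
\end{proposition}

\begin{proof}
The event $\cH_+\in\cS$ is shift invariant. If it had probability $1$, then by Lemma \ref{L:equiv} some element of $\cS$ would have a finite orbit. The intersection of this orbit would be a $G$-invariant element of $\cS$, contradicting Definition \ref{D:adm}(2). So, by ergodicity, $\cH\sd\cH_+$ is almost surely infinite. It follows that $e(w_n)\to\infty$, and by \eqref{E:balance} that $\#(\cH\setminus\cH_n)\to\infty$.

An element of $\cH\setminus\cH_n$ which is not in $\xi$ is crossed both at a time $\le n$ and at a time $>n$. Hence
$$\#(\cH\setminus\cH_n)\le\#\xi+\#J(\theta^n\omega).$$
The last term is a finite stationary sequence, so it is almost surely bounded along a subsequence. Therefore $\xi$ is infinite.
\end{proof}

\section{Existence of sets of general type}\label{S:exist}

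We now prove Theorem \ref{T:exist}. The idea is to look at logarithmic forms with no poles along the divisors in $\cH_-\cap\cH_+$. There are infinitely many independent such forms, so the relations between them produce non-constant functions. These generate a subfield which depends equivariantly on the sample path, and primitivity forces it to be everything.

Let $N\subset\cD$ be any set such that $N\setminus\cH$ is finite, and let $\cL(N)$ be the space of logarithmic forms which are regular along all elements of $N$. Choose $\eta_1,\dots,\eta_k\in\cL(N)$ which form a basis of the $\C(X)$-span of $\cL(N)$. Every $\eta\in\cL(N)$ can be written uniquely as
\begin{equation}\label{E:coeff}
\eta=\sum_{i=1}^k\varphi_i\eta_i,\qquad\varphi_i\in\C(X).
\end{equation}
We define $F(N)$ as the algebraic closure in $\C(X)$ of the field generated over $\C$ by all these coefficients $\varphi_i$. It does not depend on the choice of the $\eta_i$, since the entries of a change of basis are themselves coefficients. Hence $F(gN)=gF(N)$ for all $g\in\Bir(X)$, where $g$ acts on functions by $\varphi\mapsto\varphi\circ g^{-1}$.

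\begin{lemma}\label{L:field}
Let $N\subset\cD$ be such that $N\setminus\cH$ is finite.
\begin{enumerate}
\item If $\cH\setminus N$ is infinite, then $F(N)\neq\C$.
\item If $F(N)=\C(X)$, then there is a set of general type disjoint from $N$.
\item For every sufficiently large finite set $Y\subseteq\cH\setminus N$, the set $N_Y:=N\cup(\cH\setminus Y)$ satisfies $F(N_Y)=F(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $l$ hypersurfaces in $\cH\setminus N$ and a log resolution $W\to X$ of their union. Let $B$ consist of their strict transforms and all exceptional divisors. Then $B$ has $l+\rho(W)-\rho(X)$ components, so by \eqref{E:res} the sections of $\Omega^1_W(\log B)$ form a space of dimension at least $l-\rho(X)$. They are all regular along $N\cap\cH$, and regularity along an element of $N\setminus\cH$ is one linear condition. As $l$ is arbitrary, $\cL(N)$ is infinite dimensional over $\C$. So the coefficients in \eqref{E:coeff} cannot all be constant.

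(2) Logarithmic forms are closed, so \eqref{E:coeff} gives $\sum_i d\varphi_i\wedge\eta_i=0$. Taking the wedge product with all $\eta_j$ for $j\neq i$, we get $d\varphi_i\wedge\eta_1\wedge\dots\wedge\eta_k=0$. Thus the differential of every coefficient lies in the $\C(X)$-span of $\eta_1,\dots,\eta_k$. Since $F(N)=\C(X)$, it follows that $k=d$.

Choose a finite subset $\cL_0\subset\cL(N)$, containing $\eta_1,\dots,\eta_d$, whose coefficients generate a field of transcendence degree $d$. Let $W_0$ be a model which dominates $X$, on which the finitely many elements of $N\setminus\cH$ are hypersurfaces, and on which all forms in $\cL_0$ are logarithmic along a common simple normal crossing divisor. Let $B$ be the union of their polar hypersurfaces on $W_0$. Then $N\subseteq\Div(W_0)$, and no component of $B$ belongs to $N$.

Wedge products of $d$ forms in $\cL_0$ are sections of $K_{W_0}+B$. By Cramer's rule, every coefficient of a form in $\cL_0$ is a quotient of two such sections. Hence $K_{W_0}+B$ is big, and the set $P$ given by Lemma \ref{L:source} is disjoint from $N$.

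(3) A form has finitely many poles on $X$, so $\cL(N)$ is the increasing union of the spaces $\cL(N_Y)$. As $F(N)$ has finite transcendence degree, it is the algebraic closure of the field generated by the coefficients of finitely many forms. It suffices to take $Y$ so large that $\cL(N_Y)$ contains these forms and $\eta_1,\dots,\eta_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exist}]
Let $N(\omega):=\cH_-\cap\cH_+$. The set $N(\omega)\setminus\cH$ is contained in $J$, so it is almost surely finite by Proposition \ref{P:conv}. The set $\cH\setminus N(\omega)$ consists of walls and contains $\xi$, so it is almost surely infinite by Proposition \ref{P:infinite}. By Lemma \ref{L:field}(1), we have $F(N(\omega))\neq\C$.

Enumerate $\cW$, and let $Y_j$ consist of the first $j$ elements of $\cH\setminus N(\omega)$. The sets $N(\omega)_{Y_j}$ lie in $\cS$, and by Lemma \ref{L:field}(3) we have $F(N(\omega)_{Y_j})=F(N(\omega))$ for large $j$. Hence $\omega\mapsto F(N(\omega))$ is a measurable equivariant map to the countable $G$-set $\{F(N'):N'\in\cS\}$. By Lemma \ref{L:equiv}, the field $F(N(\omega))$ is almost surely invariant under a finite index subgroup of $G$. It is different from $\C$ and algebraically closed in $\C(X)$, so by strong primitivity it equals $\C(X)$.

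Thus, almost surely, $N(\omega)$ is contained in some $N'\in\cS$ with $F(N')=\C(X)$. As $\cS$ is countable, there is a fixed such $N'$ which contains $N(\omega)$ with positive probability. The theorem follows by applying Lemma \ref{L:field}(2) to $N'$.
\end{proof}

\section{The Poisson boundary}\label{S:poisson}

We now complete the proof of Theorem \ref{T:main}. We will construct small sets $Q_n(\xi)\subset G$ which contain $w_n$ infinitely often. By the entropy criterion, this shows that $\cH_+$ gives the Poisson boundary. It is not yet enough for $\xi$, which is not known to be equivariant. So we also show that the elements of $Q_n(\xi)$ predict the final position of every wall, and this recovers $\cH_+$ from $\xi$.

\subsection{Good times}

Fix $P$ as in Theorem \ref{T:exist}, and let $s:=\#P$. By Proposition \ref{P:conv}, there is $k_0$ such that the following event has positive probability: $P\cap\cH_-\cap\cH_+=\varnothing$, and no element of $P$ is crossed at a time $t\le-k_0$. We call a time $n\ge k_0$ \emph{good} if $\theta^n\omega$ lies in this event. By the ergodic theorem, there are almost surely infinitely many good times.

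If $n$ is good, then no element of $w_nP$ is crossed at a time $t\le0$. Hence $w_nP\cap\cH=w_nP\cap\cH_-$, and this set is disjoint from $\cH_+$. Therefore
\begin{equation}\label{E:good}
w_nP\cap\cH\subseteq\xi\qquad\text{for every good time }n.
\end{equation}

\subsection{The candidate sets}

Let $h:=H(\mu)+1$ and $R_n:=2nr_n$, so that $\log R_n=o(n)$. Define
$$T_n:=\{g\in G:\mu^{*n}(g)\ge\exp(-hn),\ e(g)\le R_n\},\qquad Z_n:=\bigcup_{g\in T_n}(\cH\sd g\cH).$$
These sets are not random, and they satisfy $\#T_n\le\exp(hn)$ and $\#Z_n\le R_n\exp(hn)$. Choose an integer $q\ge1$ and a number $0<\epsilon<1$ such that
$$c_1^{\,q}\exp(h/2)<1,\qquad c\exp(h\epsilon/2)<1 .$$
From now on, we write $m:=\lfloor\epsilon n\rfloor$.

\begin{lemma}\label{L:typical}
Almost surely, for all sufficiently large $n$:
\begin{enumerate}
\item $w_n\in T_n$, $w_m\in T_m$, and $\sum_{t=1}^{qn}e(g_t)\le R_{qn}$;
\item no element of $T_nP$ is crossed at a time $t>qn$;
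\item $w_nP\cap Z_m=\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
All but finitely many times are ordinary, so $e(w_n)\le\sum_{t=1}^ne(g_t)\le R_n$ for large $n$. Moreover, $\mu^{*n}(w_n)\ge\mu(g_1)\cdots\mu(g_n)$, which by the law of large numbers is at least $\exp(-hn)$ for large $n$. This gives (1).

By Proposition \ref{P:conv}(1), the probability that an element of $T_nP\cap\cW$ is crossed at an ordinary time $t>qn$ is at most $C_1c_1^{qn}(s\exp(hn))^{1/2}$. By Lemma \ref{L:gap}, applied to $P\cap\cW$ and $Z_m$, the probability that (3) fails is at most $Cc^n(sR_m\exp(hm))^{1/2}$. Both bounds are summable by our choice of $q$ and $\epsilon$, so (2) and (3) follow from Borel--Cantelli.
\end{proof}

We now define
$$Q_n(\xi):=\{g\in T_n\ :\ gP\cap\cH\subseteq\xi,\ \ gP\cap Z_m=\varnothing\}.$$
This is a measurable function of $\xi$ alone. By \eqref{E:good} and Lemma \ref{L:typical}, almost surely
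\begin{equation}\label{E:io}
w_n\in Q_n(\xi)\qquad\text{for infinitely many }n.
\end{equation}

To estimate its size, we compare $Q_n(\xi)$ with a set which does not depend on the first $m$ steps of the walk. Let
$$U_n:=\bigcup_{m<t\le qn}w_m^{-1}E_t,\qquad Q_n':=\{f\in G: e(f)\le2R_n,\ fP\cap\cH\subseteq U_n\}.$$
Both sets are functions of $g_{m+1},\dots,g_{qn}$. By Theorem \ref{T:count}, applied with $S=U_n\cap\cH$,
\begin{equation}\label{E:size}
\#U_n\le R_{qn}\quad\Longrightarrow\quad\#Q_n'\le C_P(2R_n+R_{qn})^s ,
\end{equation}
and the right-hand side is a non-random quantity of size $\exp(o(n))$.

\begin{lemma}\label{L:compare}
Almost surely, for all sufficiently large $n$, we have $\#U_n\le R_{qn}$ and $Q_n(\xi)\subseteq w_mQ_n'$.
\end{lemma}

\begin{proof}
Assume that the conclusions of Lemma \ref{L:typical} hold. The bound on $\#U_n$ follows from (1). Let $g\in Q_n(\xi)$ and $f:=w_m^{-1}g$. Then $e(f)\le R_m+R_n\le2R_n$.

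Since $w_m\in T_m$, we have $\cH\sd\cH_m\subseteq Z_m$. As $gP$ avoids $Z_m$, it follows that
$$gP\cap\cH_m=gP\cap\cH\subseteq\xi .$$
So any $v\in gP\cap\cH_m$ lies outside $\cH_+$, and is therefore crossed at some time $t>m$. Since $v\in T_nP$, we have $t\le qn$ by (2). Hence $fP\cap\cH=w_m^{-1}(gP\cap\cH_m)\subseteq U_n$, as required.
\end{proof}

\subsection{Recovering the limit}

\begin{proposition}\label{P:recover}
Almost surely, for every $v\in\cW$ and all sufficiently large $n$, every $g\in Q_n(\xi)$ satisfies
$$v\in g\cH\iff v\in\cH_+ .$$
\end{proposition}

\begin{proof}
As $\cW$ is countable, we may fix $v$. Let
$$V_n:=\bigcup_{f\in Q_n'}(\cH\sd f\cH)\subset\cW .$$
By \eqref{E:size}, if $\#U_n\le R_{qn}$ then $\#V_n\le2R_nC_P(2R_n+R_{qn})^s$. The pair $(U_n,V_n)$ is independent of $w_m$. Conditioning on it and applying Lemma \ref{L:gap}, we get
$$\PP(\#U_n\le R_{qn}\text{ and }v\in w_mV_n)\le c^m\exp(o(n)),$$
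which is summable. By Borel--Cantelli and Lemma \ref{L:compare}, almost surely $v\notin w_mV_n$ for all large $n$.

For large $n$, any $g\in Q_n(\xi)$ equals $w_mf$ for some $f\in Q_n'$, so
$$\cH_m\sd g\cH=w_m(\cH\sd f\cH)\subseteq w_mV_n .$$
Thus $v\in g\cH$ if and only if $v\in\cH_m$. For large $n$, this holds if and only if $v\in\cH_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Statement (1) is Proposition \ref{P:conv}, and $\xi$ is infinite by Proposition \ref{P:infinite}. By \eqref{E:io}, the set $Q_n(\xi)$ is almost surely non-empty for infinitely many $n$. For each such $n$, let $f_n(\xi)$ be its first element in a fixed enumeration of $G$. By Proposition \ref{P:recover}, the sets $f_n(\xi)\cH$ converge pointwise to $\cH_+$. So $\cH_+$ is almost surely a measurable function of $\xi$, proving (2).

The map $b(\omega):=\cH_+\cap\cW$, with values in $\{0,1\}^{\cW}$, defines a $\mu$-boundary, and $\xi=(\cH\cap\cW)\setminus b$. The sets $Q_n(\xi)$ are thus measurable functions of $b$. By \eqref{E:size} and Lemma \ref{L:compare}, they almost surely have size at most $\exp(o(n))$, and by \eqref{E:io} they contain $w_n$ infinitely often. By Corollary \ref{C:crit}, the map $b$ gives the Poisson boundary. By (2), the random variables $b$ and $\xi$ determine each other, which proves (3).
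\end{proof}

\section{Application to the Cremona groups}

Let $X=\PP^d$. By \eqref{E:jac}, a measure with finite first moment satisfies the moment condition of Theorem \ref{T:main}. So, to prove Theorems \ref{T:cremona} and \ref{T:volume}, it remains to check that the groups which appear there are admissible.

Note that a subfield $F\subset\C(X)$ of transcendence degree $0<k<d$ defines a singular foliation of codimension $k$, namely the common kernel of the forms $d\varphi$ for $\varphi\in F$. Any birational map which preserves $F$ preserves this foliation.

\subsection{Groups with a Zariski dense linear subgroup}

We first record a consequence of Furstenberg's lemma (see \cite[Section 3.2]{Zim}). Recall that it implies that an unbounded, strongly irreducible group of projective transformations over a local field preserves no probability measure on projective space.

\begin{lemma}\label{L:dense}
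A Zariski dense subgroup $\Gamma<\PGL_{d+1}(\C)$ has no invariant mean on $\cD$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3]{Tits}, we may assume that $\Gamma$ is free of rank two. It is then defined over a finitely generated field $k$. It contains a regular semisimple element, which has infinite order, so by \cite[Lemma 4.1]{Tits} there is a local field $k'\supset k$ over which $\Gamma$ is unbounded. Let $\mathfrak g$ be the Lie algebra of $\PGL_{d+1}$ over $k'$.

We claim that $\Gamma$ preserves no probability measure on the Grassmannian of $j$-planes in $\mathfrak g$, for $0<j<\dim\mathfrak g$. Since $\mathfrak g$ is simple, each such plane has a non-zero projection to some non-trivial irreducible summand of $\bigwedge^j\mathfrak g$. An invariant measure would therefore give a non-zero finite invariant measure on the projective space of one of these summands. This contradicts Furstenberg's lemma.

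For $v\in\cD$, the stabilizer $\Gamma_v$ preserves the center of $v$, which is a proper subvariety of $\PP^d$. So the Lie algebra of the Zariski closure of $\Gamma_v$, which is defined over $k$, gives a proper subspace $\mathfrak h(v)\subset\mathfrak g$. The map $v\mapsto\mathfrak h(v)$ is equivariant, and it sends an invariant mean to an invariant probability measure on the compact space of proper subspaces. By the claim, the mean gives full weight to the set of $v$ with $\mathfrak h(v)=0$. On this set $\Gamma$ acts with finite stabilizers, so $\Gamma$ is amenable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cremona}]
Let $\Gamma<G$ be Zariski dense in $\PGL_{d+1}(\C)$. By Lemma \ref{L:dense}, there is no $G$-invariant mean on $\cW$.

Finite index subgroups of $\Gamma$ are Zariski dense, and preserving a given foliation is a closed condition on a linear map. So a foliation preserved by a finite index subgroup of $G$ is preserved by $\PGL_{d+1}(\C)$. Since the stabilizer of a point acts irreducibly on the tangent space, there is no such foliation of codimension $0<k<d$. Thus $G$ is strongly primitive.

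Finally, suppose that $N\subset\cD$ is $G$-invariant and $N\sd\cH$ is finite. Then $N\sd\cH$ is $\Gamma$-invariant, so it is empty by Lemma \ref{L:dense}. Hence $G$ preserves $\cH$ and consists of linear maps, contrary to the hypothesis.
\end{proof}

\subsection{Volume preserving groups}

\begin{proof}[Proof of Theorem \ref{T:volume}]
Let $\Gamma<G$ have finite index in $\SL_d(\Z)$, and let $\mathbb T:=(\C^*)^d$. The order $\ord_v\lambda$ of the volume form along $v\in\cD$ is constant on $G$-orbits. It equals $-1$ on the coordinate hyperplanes, and $0$ on the set $\cH_0$ of all other hypersurfaces. In particular, $\ord_v\lambda\le0$ for every wall $v$.

We claim that any $v$ with $\ord_v\lambda\le0$ has an infinite $\Gamma$-orbit. Suppose that $v$ is fixed by a finite index subgroup $\Gamma'$. Its restriction to monomials is a $\Gamma'$-invariant linear form on $\Z^d$, hence zero, so the center of $v$ meets $\mathbb T$. As $\lambda$ is regular on $\mathbb T$ and $\ord_v\lambda\le0$, it follows from (D1) that $v$ is a hypersurface of $\mathbb T$. The Newton polytope of its equation is not a point, and it is $\Gamma'$-invariant up to translation. This is impossible, which proves the claim.

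Since $d\ge3$, the group $\Gamma$ has property (T). An invariant mean on $\cW$ would thus give a non-zero $\Gamma$-invariant vector in $\ell^2(\cW)$, and hence a finite orbit. By the claim, there is no such mean.

If a finite index subgroup of $\Gamma$ preserves a foliation, choose a torsion point of $\mathbb T$ at which the foliation is regular. The stabilizer of this point again has finite index, so it acts irreducibly on the tangent space. Hence the foliation has codimension $0$ or $d$, and $G$ is strongly primitive.

Finally, suppose that $N\subset\cD$ is $G$-invariant and $N\sd\cH$ is finite. The set $N_0:=\{v\in N:\ord_v\lambda=0\}$ is $G$-invariant, and $N_0\sd\cH_0$ is finite and $\Gamma$-invariant. By the claim, $N_0=\cH_0$. So $G$ preserves the group of rational functions with no zeros or poles on $\mathbb T$, which are the constant multiples of monomials. Hence $G$ acts on $\mathbb T$ by automorphisms, contrary to the hypothesis.
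\end{proof}

\end{document}
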